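\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Bogoliubov theory and surface energy for the Bose gas\\ in a box with Neumann boundary conditions}
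\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $n$ bosons in a cube of side $\ell$ with Neumann boundary conditions. The interaction is any repulsive radial potential of finite range, hard spheres included. In the Gross--Pitaevskii regime and beyond it, for $n\le\ell^{1+\delta}$, we determine the ground state energy, the condensate depletion and the low-lying spectrum up to errors that vanish as $\ell\to\infty$. The energy contains a logarithmic surface term with an explicit universal coefficient.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Consider $n$ bosons in a cube of side $\ell$, interacting through a measurable, radial, compactly supported potential $V:\R^3\to[0,\infty]$ that does not vanish almost everywhere. After rescaling the cube to $\Lambda=[0,1]^3$, the Hamiltonian is
\begin{equation}\label{eq:H}
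H_{n,\ell}=-\sum_{i=1}^n\Delta_i+\sum_{i<j}^n\ell^2V\big(\ell(x_i-x_j)\big).
\end{equation}
We define it by its quadratic form on the permutation symmetric functions in $H^1(\Lambda^n)$ with finite potential energy. This amounts to Neumann boundary conditions on $\partial\Lambda$. The eigenvalues, repeated according to multiplicity, are $e_{n,\ell}=e^{(0)}_{n,\ell}\le e^{(1)}_{n,\ell}\le\dots$. In the original units the ground state energy is $E(n,\ell)=\ell^{-2}e_{n,\ell}$, and the density is $\rho=n/\ell^3$. The scattering length $\fa>0$ is given by
\begin{equation}\label{eq:a}
8\pi\fa=\inf_{u\in\dot H^1(\R^3)}\int_{\R^3}\big(2|\nabla u|^2+V|1-u|^2\big).
\end{equation}

In the thermodynamic limit, the energy per particle of a dilute gas obeys the Lee--Huang--Yang formula
\begin{equation}\label{eq:LHY}
4\pi\fa\rho\Big(1+\frac{128}{15\sqrt\pi}(\rho\fa^3)^{1/2}+o\big((\rho\fa^3)^{1/2}\big)\Big).
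\end{equation}
The lower bound is due to \cite{FS1,FS2}. The upper bound was proved in \cite{YY}, and for hard spheres and general potentials in \cite{BBCOS1,BBCOS2}. Neumann boxes enter this problem because their energies bound that of a larger system from below \cite{LY}.

The Gross--Pitaevskii regime is the one where $n/\ell$ is of order one. On the torus, condensation with optimal rate was proved in \cite{BBCS4}. The energy up to $o(1)$ and the excitation spectrum were obtained in \cite{BBCS3}. These results have been extended to larger $n/\ell$ \cite{BCapS,Br}, to the next order \cite{COSS} and to non-radial potentials \cite{RT}, always for integrable $V$. For hard spheres on the torus, an upper bound with precision $o(1)$ is known \cite{BCOPS}.

The Neumann problem was studied by Boccato and Seiringer \cite{BS}. For bounded $V$ multiplied by a sufficiently small coupling constant, and for $n\le\ell$, they proved
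\begin{equation}\label{eq:BS}
\Big|e_{n,\ell}-4\pi\fa\frac{n^2}{\ell}\Big|\le C\Big(\frac n\ell+\frac{n^2}{\ell^2}\ln\ell\Big).
\end{equation}
They also showed that a state with energy at most $e_{n,\ell}+\zeta$ has at most $C(\zeta+n/\ell)$ particles outside the condensate on average. Lower bounds of Lee--Huang--Yang precision in Neumann boxes were later obtained in \cite{HHNST} and, for strong potentials, in \cite{FJGMOT}. Their errors are larger than the effect of the boundary. Condensation in larger Neumann boxes, with a non-optimal rate, is proved in \cite{CLN,J}. The recent preprints \cite{O1,O2,O3} treat condensation and depletion of ground states when the thermodynamic limit is taken before the dilute limit.

\medskip

In this paper we remove the smallness and boundedness assumptions of \cite{BS}, allow $n/\ell$ to grow like a power of $\ell$, and replace the estimates by asymptotic formulas. Let $\ph_p$, $p\in\pi\{0,1,2,\dots\}^3$, be the normalized products of cosines with $-\Delta\ph_p=p^2\ph_p$, so that $\ph_0=1$. We set
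\[
g=8\pi\fa\frac n\ell,\qquad E_p=\sqrt{|p|^4+2gp^2},
\]
and
\begin{equation}\label{eq:SD}
\cS(g)=\frac12\sum_{p\ne0}\Big[E_p-p^2-g+\frac{g^2}{2p^2}\Big],\qquad
\cD(g)=\sum_{p\neq0}\frac{p^2+g-E_p}{2E_p}.
\end{equation}
Let $0=\fe_0<\fe_1\le\fe_2\le\dots$ enumerate, with multiplicity, the finite sums $\sum_{p\ne0}m_pE_p$ with $m_p\in\{0,1,2,\dots\}$.

\begin{theorem}\label{thm}
There is a universal $\delta>0$ with the following property. Let $V$ be as above. Then there are $\fb\in\R$ and $C,\ell_0>0$, depending only on $V$, such that the following statements hold for $\ell\ge\ell_0$ and $2\le n\le\ell^{1+\delta}$, with $R_{n,\ell}=\min\{n/\ell,\ell^{-\delta}\}$.
\begin{itemize}
\item[i)] The ground state energy satisfies
\begin{equation}\label{eq:energy}
\Big|e_{n,\ell}-4\pi\fa\frac{n(n-1)}\ell+\big(12\pi\fa^2\ln\ell-\fb\big)\frac{n^2}{\ell^2}-\cS(g)\Big|\le CR_{n,\ell}.
\end{equation}
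\item[ii)] Let $\psi$ be normalized, with $\langle\psi,H_{n,\ell}\psi\rangle\le e_{n,\ell}+\zeta$, and let $\gamma^{(1)}$ be its one-particle density matrix, of trace one. Then $n_+=n\big(1-\langle\ph_0,\gamma^{(1)}\ph_0\rangle\big)$ satisfies
\begin{equation}\label{eq:depl}
\big|n_+^{1/2}-\cD(g)^{1/2}\big|\le C(\zeta+R_{n,\ell})^{1/2}.
\end{equation}
In particular,
\begin{equation}\label{eq:BEC}
1-\langle\ph_0,\gamma^{(1)}\ph_0\rangle\le C\Big(\frac\zeta n+\frac1\ell+\rho^{1/2}\Big).
\end{equation}
\item[iii)] For every $j\ge1$ there are $C_j,\ell_j$, depending only on $j$ and $V$, such that, if in addition $\ell\ge\ell_j$ and $n\ge\ell^{1-\delta}$,
\begin{equation}\label{eq:spec}
\big|e^{(j)}_{n,\ell}-e_{n,\ell}-\fe_j\big|\le C_j\ell^{-\delta}.
\end{equation}
\end{itemize}
\end{theorem}

\noindent\textit{Remarks.}
\begin{enumerate}
\item For $n\le\ell$, \eqref{eq:energy} and \eqref{eq:BEC} contain both estimates of \cite{BS}. For $n=\ell=N$ we obtain
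\[
e_{N,N}=4\pi\fa(N-1)-12\pi\fa^2\ln N+\fb+\cS(8\pi\fa)+\cO(N^{-\delta}).
\]
It was remarked in \cite{BS} that the logarithm in \eqref{eq:BS} is sharp, and this formula gives its coefficient. The constant $\fb$ involves a two-body problem in a half-space, see \eqref{eq:b}.
\item To our knowledge, neither the lower bound in i) nor the spectrum in iii) was previously known for hard spheres, with any boundary condition.
\item The exponent $\delta$ that comes out of the proof is small, and we have not computed it. Some restriction on $n$ is to be expected: the third order term of \cite{COSS} suggests a correction of size $n^3\ell^{-4}\ln\ell$, which stops being small around $n=\ell^{4/3}$. We do not reach this threshold.
\end{enumerate}

As in \cite{BS}, the proof is built on the ground state of the two-body problem in the Neumann box. We estimate it without any reference to the size of $V$, and we use no unitary renormalization. For the lower bound we complete squares, following Brooks \cite{Br}; see also \cite{FS1,FS2}. States with many excitations are excluded by the cell method of \cite{LY}, applied to overlapping partitions as in \cite{J}. The replacement of $V$ by an integrable potential, as in \cite{FS2,FJGMOT}, is done here by an explicit formula.

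For the upper bound we use a Jastrow function, as is customary for hard spheres \cite{BCOPS,BBCOS1}. We do not truncate the two-body solution and we do not expand the product. Instead we regard the square of the trial state as a classical Coulomb gas, and compute its fluctuations by resampling one particle, in the spirit of Stein's method.

When $n/\ell$ is large, part of the logarithm in \eqref{eq:energy} is cancelled by $\cS(g)$. What remains depends only on the density and is proportional to the area $6\ell^2$ of the boundary.

\begin{cor}\label{cor}
Let $V$ and $\delta$ be as in Theorem \ref{thm}. For $\ell\ge\ell_0$ and $1\le\rho\ell^2\le\ell^\delta$,
\begin{equation}\label{eq:surface}
E(n,\ell)=4\pi\fa\rho^2\ell^3\Big(1+\frac{128}{15\sqrt\pi}(\rho\fa^3)^{1/2}\Big)-6\ell^2\,\pi\fa^2\rho^2\ln\frac1{\rho\fa^3}+\cO(\rho^2\ell^2).
\end{equation}
Moreover, every ground state satisfies
\[
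1-\langle\ph_0,\gamma^{(1)}\ph_0\rangle=\frac8{3\sqrt\pi}(\rho\fa^3)^{1/2}+\cO(\ell^{-1}).
\]
\end{cor}

It is natural to expect that the surface term in \eqref{eq:surface} persists as $\ell\to\infty$ at fixed small density. We do not prove this.

\medskip

Section \ref{sec:setting} fixes the notation and states three propositions. The lower bound is proved in Section \ref{sec:lower} and the upper bound in Section \ref{sec:upper}. Section \ref{sec:proofs} deduces Theorem \ref{thm} and Corollary \ref{cor}. The two-body problem is treated in Appendix \ref{app}.

\section{Excitation Hamiltonians}\label{sec:setting}

The operator \eqref{eq:H} is unchanged if $V$ and $\ell$ are replaced by $R^2V(R\,\cdot)$ and $\ell/R$. We may therefore assume that $V$ is supported in the unit ball, so that $\fa\le1$. Except in the last step of the proof of Theorem \ref{thm}, we assume that $V$ is bounded. \emph{The constants $C,c>0$, and the threshold above which $\ell$ counts as large, may depend on a positive lower bound for $\fa$, but not otherwise on $V$.} We always take $\ell$ large and write
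\[
\eps=\ell^{-1},\qquad L=\ln\ell,\qquad \nu=n\eps,\qquad V_\eps=\eps^{-2}V(\cdot/\eps),\qquad H=H_{n,\ell}.
\]
The scattering solution $f_0$ solves $(-2\Delta+V)f_0=0$. It is radial and satisfies (see \cite[Appendix C]{LSSY})
\begin{equation}\label{eq:f0}
0<f_0\le1,\qquad 0\le f_0'(s)\le\frac{\fa}{s^2},\qquad f_0(s)=1-\frac\fa s\ \ (s\ge1),\qquad \int Vf_0=8\pi\fa.
\end{equation}

On $\Omega=\Lambda\times\Lambda$ we write $r=|x-y|$ and $h_0=-\Delta_x-\Delta_y$, with Neumann conditions. Let $f>0$ be the ground state of $h_0+V_\eps(x-y)$, normalized by $\int_\Omega f=1$, and let $\lambda$ be its energy. The function $f$ is symmetric and belongs to $W^{2,q}(\Omega)$ for all $q<\infty$. We set
\[
w=1-f,\qquad\sigma=V_\eps f,\qquad\text{so that}\qquad \int_\Omega\sigma=\lambda,\qquad h_0w=\sigma-\lambda f.
\]
We denote by $G$ and $\cG$ the inverses of $-\Delta$ on $\Lambda$ and of $h_0$ on $\Omega$, extended by zero on the constants. Operators are identified with their kernels, and $\|\cdot\|_{S^q}$ is the Schatten norm. Let $B$ be the operator with kernel $\nabla_xw(x,y)$, and let $w_p=\int w(\cdot,y)\ph_p(y)dy$.

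\begin{prop}\label{prop:two}
The following estimates hold.
\begin{itemize}
\item[i)] There is $\fb$, independent of $\eps$, with $|\fb|\le C$ and
\begin{equation}\label{eq:lambda}
\lambda=8\pi\fa\eps-24\pi\fa^2\eps^2L+2\fb\eps^2+\cO(\eps^{5/2}L).
\end{equation}
\item[ii)] We have $-C\eps\le w\le1$ and
\begin{gather}
|w|\le\frac{C\eps}{r+\eps},\qquad|w-4\pi\fa\eps G|\le\frac{C\eps^2L}{r^2},\label{eq:w}\\
|w-\cG\sigma|\le C\eps^2,\qquad|\nabla(w-\cG\sigma)|\le C\eps^2L.\label{eq:wG}
\end{gather}
\item[iii)] For $u\in C^1(\Omega)$ and $\xi\in H^1(\Lambda)$,
\begin{equation}\label{eq:T}
\Big|\int_\Omega\sigma(x,y)u(x,y)\xi(x)\,dxdy-8\pi\fa\eps\int_\Lambda u(x,x)\xi(x)\,dx\Big|\le C\eps^2L\|u\|_{C^1}\|\xi\|_{H^1}.
\end{equation}
Moreover, for $p\ne0$,
\begin{equation}\label{eq:wp}
\|w_0\|_{H^1}\le C\eps^2L,\qquad\|w_p-4\pi\fa\eps p^{-2}\ph_p\|_{H^1}\le C|p|\eps^2L.
\end{equation}
\item[iv)] If $|u|\le1$, then $k=\cG(\sigma u)$ satisfies $\|k\|_2+\|\nabla_xk\|_{\op}\le C\eps$. If the kernel of $B'$ is bounded in modulus by $|\nabla_xw|$, and $\chi$ is a function on $\Lambda$ with $|\chi|\le1$, then
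\[
\|B'\|_\op\le C\eps,\qquad\|B'\|_{S^2}\le C\eps^{1/2},\qquad\|\chi B'\|_{S^4}\le C\eps\big(\|\chi\|_2^{1/2}+\eps^{1/4}\big).
\]
If the kernel is bounded by $|\nabla_xw|\,\eps/(r+\eps)$, then $\|B'\|_\op\le C\eps^2L$.
\item[v)] We have $\int_{\Omega\times\Omega}\sigma(z)\sigma(z')|\cG(z,z')|\,|z-z'|^2dzdz'\le C\eps^2$.
\end{itemize}
\end{prop}

The proof is given in Appendix \ref{app}.

Let $a_p=a(\ph_p)$ be the usual annihilation operators, $Q=1-|\ph_0\rangle\langle\ph_0|$, and $\cN=\sum_{p\ne0}a_p^*a_p$. Following \cite{LNSS}, we identify $L^2_s(\Lambda^n)$ with the subspace $\cN\le n$ of the Fock space $\cF_+$ over $QL^2(\Lambda)$. Under these identifications the $a_p$ with $p\neq0$ are the annihilation operators of $\cF_+$, while $a_0$ acts on an $n$-particle state as $\sqrt{n-\cN}$.

For a cutoff $K\ge\pi$ let $\cL=\{p:0<|p|\le K\}$. Let $Q_H$ be the projection onto the modes $|p|>K$, and let $\cN_H$ count the particles in them. We write
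\[
A\lesssim A'\quad\text{or}\quad A=\cO_K(A')\qquad\text{if}\qquad|A|\le CK^mA'
\]
for some numerical exponent $m$. Only finitely many such exponents occur. The main case is
\begin{equation}\label{eq:regime}
K=\eps^{-\theta},\qquad K^{-1/4}\le\nu\le K^{1/100},
\end{equation}
where the universal constant $\theta>0$ is so small that $K^{m+2}\le\eps^{-1/200}$ for all these exponents. In this case $L\lesssim1$, $n\lesssim\eps^{-1}$ and $n^{-1}\lesssim\eps$.

Define $\vartheta_p\ge0$ by $e^{2\vartheta_p}=E_p/p^2$, and let $b_p=\cosh(\vartheta_p)a_p+\sinh(\vartheta_p)a_p^*$. Then
\begin{equation}\label{eq:diag}
(p^2+g)a_p^*a_p+\frac g2(a_p^2+a_p^{*2})=E_pb_p^*b_p+\frac12(E_p-p^2-g).
\end{equation}
We will compare $H$ with $C_{n,\ell}+\bH$, where
\[
C_{n,\ell}=\frac{n(n-1)}2\lambda+\cS(g),\qquad\bH=\sum_{p\in\cL}E_pb_p^*b_p+\frac14K^{1/2}\cN_H.
\]
Let $\cS_K$ and $\cD_K$ be the sums \eqref{eq:SD} restricted to $\cL$. Their terms are nonnegative, those of $\cD$ being $\sinh^2\vartheta_p$, and
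\begin{equation}\label{eq:tails}
\cS\le Cg^3,\quad\cS-\cS_K\le\frac{Cg^3}K,\qquad\cD\le C\min\{g^2,g^{3/2}\},\quad\cD-\cD_K\le\frac{Cg^2}K.
\end{equation}
Since $a_p=\cosh(\vartheta_p)b_p-\sinh(\vartheta_p)b_p^*$ and $\|b_p^*\xi\|^2=\|b_p\xi\|^2+\|\xi\|^2$, we have
\[
\big|\|a_p\xi\|-\sinh(\vartheta_p)\|\xi\|\big|\le e^{\vartheta_p}\|b_p\xi\|\le E_p^{1/2}\|b_p\xi\|.
\]
Consequently, for $\xi\in\cF_+$,
\begin{equation}\label{eq:ND}
\big|\|\cN^{1/2}\xi\|-\cD_K^{1/2}\|\xi\|\big|\le C\|\bH^{1/2}\xi\|.
\end{equation}

\begin{prop}\label{prop:lower}
\begin{itemize}
\item[i)] There is $\nu_0>0$ such that, for $\nu\le\nu_0$,
\[
H\ge\tfrac12n(n-1)\lambda+c\,\cN-C\nu.
\]
\item[ii)] Assume \eqref{eq:regime}. There are functions $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$ and $\chi_2(m)=0$ for $m\le\eps^{-1/2}$, such that for all normalized $\psi$, with $\psi_i=\chi_i(\cN)\psi$,
\begin{equation}\label{eq:lower}
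\langle\psi,H\psi\rangle\ge C_{n,\ell}-CK^{-1/4}+(1-K^{-1})\langle\psi_1,\bH\psi_1\rangle+c\langle\psi_2,\cN\psi_2\rangle.
\end{equation}
\end{itemize}
\end{prop}

To define the trial state, set $\kappa_0=0$, $\kappa_p=E_p/p^2-1$ for $p\in\cL$, and $\kappa_p=g/p^2$ for $|p|>K$. For $p\in\cL$ we have $g/p^2=\kappa_p+\kappa_p^2/2$. Let
\begin{equation}\label{eq:trial}
\gamma(x,y)=\frac1{4n}\sum_{p\in\cL}\kappa_p^2\ph_p(x)\ph_p(y),\qquad\tilde f=fe^\gamma,\qquad\Phi=Z^{-1/2}\prod_{i<j}\tilde f(x_i,x_j),
\end{equation}
with $Z$ chosen so that $\|\Phi\|=1$. We write $\E$ for the expectation in the probability measure $\Phi^2dx$, and
\[
\rho_p=\sum_j\ph_p(x_j),\qquad X_p=(1+\kappa_p)^{1/2}n^{-1/2}\rho_p.
\]

\begin{prop}\label{prop:upper}
\begin{itemize}
\item[i)] If $\nu\le\nu_0$ and $\nu_0$ is small enough, then $e_{n,\ell}\le\frac12n(n-1)\lambda+C\nu^3$.
\item[ii)] Assume \eqref{eq:regime}. Let $P$ be a monomial of degree $d$ in the $X_p$, $p\in\cL$. For $\ell$ large depending on $d$, $\E P$ differs from its value for independent standard Gaussian variables by at most $C_d\,\cO_K(\eps^{1/10})$. The power of $K$ does not depend on $d$.
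\item[iii)] Assume \eqref{eq:regime}. Then $\langle\Phi,H\Phi\rangle\le C_{n,\ell}+CK^{-1/4}$.
\end{itemize}
\end{prop}

\section{Analysis of the excitation Hamiltonian}\label{sec:lower}

\subsection{States with few excitations}

In this subsection $K$ is a free parameter. We write $\|\psi\|_+=\|(\cN+1)^{1/2}\psi\|$ and $\langle\cdot\rangle=\langle\psi,\cdot\,\psi\rangle$.

\begin{lemma}\label{lm:few}
There is a constant $K_0$ with the following property. Let $K\ge K_0$, $n\geq 2$, $\nu\le K^{1/100}$ and $\max\{\eps^{1/4},n^{-1/2}\}\le\tau\le1$. If $\psi$ is normalized and lies in the subspace $\cN\le\tau^2n$, then
\[
\langle H\rangle\ge C_{n,\ell}+\langle\bH\rangle-C\nu K^{-1/3}-\cO_K(\nu\tau)\|\psi\|_+^2.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: completing the squares.} Let $u_0=1$ and $u_q=(\ph_q\otimes1+1\otimes\ph_q)/\sqrt2$ for $q\in\cL$. The indices $\alpha,\beta$ run over $\cL\cup\{0\}$. Let $\Pi$ be the projection in $L^2_s(\Lambda^2)$ onto the span of the $u_\alpha$. Expanding $\int V_\eps|\xi-f\Pi\xi|^2\ge0$ gives
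\begin{equation}\label{eq:Vsq}
V_\eps\ge\Pi^\perp\sigma\Pi+\Pi\sigma\Pi^\perp+\Pi(\sigma+\sigma w)\Pi.
\end{equation}
With $\sigma_{\alpha\beta}=\int\sigma u_\alpha u_\beta$, define the symmetric kernels
\[
k_\alpha=\cG\Pi^\perp(\sigma u_\alpha)=\cG(\sigma u_\alpha)-\sum_{q\in\cL}q^{-2}\sigma_{\alpha q}u_q,\qquad k_{\alpha,p}=\int k_\alpha(\cdot,y)\ph_p(y)dy.
\]
Set $A_0=a_0^2$, $A_q=\sqrt2a_0a_q$, and, for $p\ne0$,
\[
c_p=a_p+\sum_\alpha a^*(k_{\alpha,p})A_\alpha.
\]
When $\sum_pp^2c_p^*c_p$ is expanded, the cross terms are $\frac12\sum_\alpha\int(h_0k_\alpha)(x,y)a_x^*a_y^*A_\alpha\,dxdy$ and its adjoint. They are the second quantization of the first two terms in \eqref{eq:Vsq}. Normal ordering the remaining term, we find
\begin{equation}\label{eq:sq}
\langle H\rangle\ge\sum_{p\ne0}p^2\|c_p\psi\|^2+\frac12\sum_{\alpha,\beta}T_{\alpha\beta}\langle A_\alpha\psi,A_\beta\psi\rangle-\mathcal R,
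\end{equation}
where
\begin{align*}
T_{\alpha\beta}&=\int(\sigma+\sigma w)u_\alpha u_\beta-\langle k_\alpha,h_0k_\beta\rangle,\\
\mathcal R&=\sum_{\alpha,\beta}\sum_pp^2\big\langle a(k_{\beta,p})A_\alpha\psi,\,a(k_{\alpha,p})A_\beta\psi\big\rangle.
\end{align*}
We shall use, for $q\in\cL$, the bounds
\begin{equation}\label{eq:A}
\|A_0\psi\|\le n,\quad\|A_q\psi\|\le\sqrt{2n}\,\|\psi\|_+,\quad\|A_0\psi\|_+\le n\|\psi\|_+,\quad\|A_q\psi\|_+\le2\tau n\|\psi\|_+.
\end{equation}

\emph{Step 2: the effective interaction.} By the symmetry of $\cG$,
\begin{align*}
T_{\alpha\beta}={}&\sigma_{\alpha\beta}+\int\sigma(w-\cG\sigma)u_\alpha u_\beta+\sum_{q\in\cL}q^{-2}\sigma_{\alpha q}\sigma_{\beta q}\\
&+\frac12\iint\sigma(z)\sigma(z')\cG(z,z')\big(u_\alpha(z)-u_\alpha(z')\big)\big(u_\beta(z)-u_\beta(z')\big)dzdz'.
\end{align*}
Hence \eqref{eq:wG}, \eqref{eq:T} and Proposition \ref{prop:two} v) give
\[
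T_{00}\ge\lambda-C\eps^3,\qquad T_{0q},\,\sigma_{0q}=\cO_K(\eps^2L),\qquad T_{qq'},\,\sigma_{qq'}=16\pi\fa\eps\,\delta_{qq'}+\cO_K(\eps^2L).
\]
We have $A_0^*A_0\ge n(n-1)-2n\cN$ and $A_q^*A_q=2a_q^*a_q(n-\cN)$. Also $n\lambda=g+\cO(\nu\eps L)$ and
\begin{equation}\label{eq:small}
n^{3/2}\eps^2L\lesssim\nu\tau.
\end{equation}
Together with \eqref{eq:A}, this yields
\begin{equation}\label{eq:step2}
\frac12\sum_{\alpha,\beta}T_{\alpha\beta}\langle A_\alpha\psi,A_\beta\psi\rangle\ge\frac{n(n-1)}2\lambda+g\sum_{p\in\cL}\langle a_p^*a_p\rangle-g\langle\cN_H\rangle-\cO_K(\nu\tau)\|\psi\|_+^2.
\end{equation}

\emph{Step 3: the remainder.} Let $B_\alpha$ have kernel $\nabla_xk_\alpha$, so that $\sum_pp^2|k_{\alpha,p}\rangle\langle k_{\alpha,p}|=B_\alpha^*B_\alpha$. We claim that
\begin{equation}\label{eq:k}
\|k_\alpha\|_2+\|B_\alpha\|_\op\lesssim\eps,\qquad\|B_\alpha\ph_0\|\lesssim\eps^2L,\qquad\|k_0-4\pi\fa\eps G\|_2\lesssim\eps^{5/4}.
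\end{equation}
The first bound follows from Proposition \ref{prop:two} iv). For the second, note that
\[
-\Delta k_{\alpha,0}=Q_H\int(\sigma u_\alpha)(\cdot,y)dy.
\]
Since $Q_H$ annihilates the function $x\mapsto u_\alpha(x,x)$, the right side is $\cO_K(\eps^2L)$ in the dual of $H^1(\Lambda)$, by \eqref{eq:T}. For the third, $k_0-w=\cO_K(\eps^2L)$ in $C^1(\Omega)$, and $|w-4\pi\fa\eps G|\le C\min\{\eps/r,\eps^2L/r^2\}$.

Next, $B\ph_p=\nabla w_p$ and $B^*\nabla\ph_p=p^2w_p$. Using \eqref{eq:wp} twice, we get
\[
B^*B\ph_p=(4\pi\fa\eps)^2p^{-2}\ph_p+\cO_K(\eps^3L)\quad\text{in }L^2(\Lambda),\qquad p\in\cL.
\]
As $\|B\|_\op\le C\eps$ and $\|B_0-B\|_\op\lesssim\eps^2L$, it follows that
\begin{equation}\label{eq:BB}
QB_0^*B_0Q\le(4\pi\fa\eps)^2\sum_{p\in\cL}p^{-2}|\ph_p\rangle\langle\ph_p|+C\eps^2Q_H+\cO_K(\eps^3L)\,Q.
\end{equation}

Put $y_{\alpha\beta}^2=\sum_pp^2\|a(k_{\alpha,p})A_\beta\psi\|^2$, so that $\mathcal R\le\sum_{\alpha,\beta} y_{\alpha\beta}y_{\beta\alpha}$. Separating the component of $k_{\alpha,p}$ along $\ph_0$ gives
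\[
y_{\alpha\beta}\le\langle A_\beta\psi,d\Gamma(QB_\alpha^*B_\alpha Q)A_\beta\psi\rangle^{1/2}+n^{1/2}\|B_\alpha\ph_0\|\,\|A_\beta\psi\|.
\]
By \eqref{eq:A}, \eqref{eq:small} and \eqref{eq:k}, the last term is $\cO_K(\nu\tau)\|\psi\|_+$. Moreover $y_{\alpha0}\lesssim\nu\|\psi\|_+$, and $y_{\alpha q}\lesssim\nu\tau\|\psi\|_+$ for $q\in\cL$. Thus only $y_{00}^2$ matters, and \eqref{eq:BB} gives
\begin{equation}\label{eq:step3}
\mathcal R\le\sum_{p\in\cL}\frac{g^2}{4p^2}\langle a_p^*a_p\rangle+C\nu^2\langle\cN_H\rangle+\cO_K(\nu\tau)\|\psi\|_+^2.
\end{equation}

\emph{Step 4: the operators $c_p$.} Let $\tilde c_p=a_p+\frac g{2p^2}a_p^*$ on $\cF_+$. Then
\begin{align*}
(c_p-\tilde c_p)\psi={}&\sum_\alpha\langle\ph_0,k_{\alpha,p}\rangle a_0^*A_\alpha\psi+\sum_{q\in\cL}a^*(Qk_{q,p})A_q\psi+a^*\Big(Qk_{0,p}-\frac{4\pi\fa\eps}{p^2}\ph_p\Big)A_0\psi\\
&+\frac{4\pi\fa\eps}{p^2}a_p^*\Big(\sqrt{(n-\cN)(n-\cN-1)}-n\Big)\psi.
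\end{align*}
Each of the four terms has norm $\cO_K(\nu\tau)\|\psi\|_+$ in $\ell^2(\{p\ne0\};\cF_+)$. For the first three this follows from \eqref{eq:A}, \eqref{eq:small} and \eqref{eq:k}. In the last, the bracket is bounded in modulus by $\cN+1\le2\tau^2n$. Since $\sum_p\|\tilde c_p\psi\|^2\lesssim\|\psi\|_+^2$, we obtain
\begin{equation}\label{eq:step4}
\sum_{p\ne0}p^2\|c_p\psi\|^2\ge\sum_{p\in\cL}p^2\|\tilde c_p\psi\|^2+K^{1/2}\sum_{|p|>K}\|\tilde c_p\psi\|^2-\cO_K(\nu\tau)\|\psi\|_+^2.
\end{equation}

We insert \eqref{eq:step2}, \eqref{eq:step3} and \eqref{eq:step4} into \eqref{eq:sq}. The terms belonging to $p\in\cL$ add up to the left side of \eqref{eq:diag} plus $g^2/(4p^2)$. For $|p|>K$ we use
\[
\tilde c_p^*\tilde c_p\ge\frac12a_p^*a_p-\frac{g^2}{4|p|^4}(a_p^*a_p+1).
\]
If $K_0$ is large, these modes contribute at least $\frac14K^{1/2}\cN_H-Cg^2K^{-1/2}$ in total. The lemma now follows from \eqref{eq:tails}.
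\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower} i)]
The case $n=1$ is trivial. For $n\ge2$, take $K=K_0$ and $\tau=1$ in Lemma \ref{lm:few}. This gives $H\ge\frac12n(n-1)\lambda+\bH-C\nu(\cN+1)$. By \eqref{eq:ND} and \eqref{eq:tails}, $\bH\ge c\,\cN-C\nu^2$, and the claim follows for small $\nu$.
\end{proof}

\subsection{States with many excitations}

\begin{lemma}\label{lm:many}
Assume \eqref{eq:regime}. Then $H\ge C_{n,\ell}+c\,\cN-\cO_K(1)$.
\end{lemma}

\begin{proof}
Divide $\Lambda$ into $J^3$ equal cubes, where $J$ is $\lceil K\rceil$ or $\lceil K\rceil+1$. Let $1-Q_J$ be the projection onto the functions that are constant on each cube. For a lower bound we impose Neumann conditions on the cubes and drop the interactions between different cubes. A cube with $m$ particles is then described by $J^2H_{m,\ell/J}$.

Set $\eps'=J\eps$, $\bar m=n/J^3$ and $m_0=\lfloor\nu_0/\eps'\rfloor$. By \eqref{eq:regime}, $m_0\ge2\bar m$. For $m\le m_0$, Proposition \ref{prop:lower} i) and \eqref{eq:lambda} give
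\[
H_{m,\ell/J}-c\,\cN\ge4\pi\fa\eps'm^2-CL\eps'm\ge4\pi\fa\eps'(2\bar mm-\bar m^2)-CL\eps'm.
\]
For $m=m_0$ the term $-\bar m^2$ can be omitted. If $m>m_0$, we split the particles into groups of size $m_0$ and one smaller group, and drop the interactions between groups. This shows that $H_{m,\ell/J}-c\,\cN$ is bounded below by the last expression for every $m$. Summing over the cubes,
\[
H\ge4\pi\fa\eps n^2-CLJ^3\nu+cJ^2\sum_{i=1}^n(Q_J)_i.
\]
Since $C_{n,\ell}=4\pi\fa\eps n^2+\cO_K(1)$, it suffices to average over the two values of $J$ and to prove
\begin{equation}\label{eq:poinc}
J^2(Q_J+Q_{J+1})\ge cQ.
\end{equation}

The projection $Q_J$ dominates its one-dimensional analogue acting in any single coordinate, and $Q$ is dominated by the sum of its three one-dimensional analogues. So we may work on $[0,1]$. For $\xi\in L^2([0,1])$ let $\alpha=(1-Q_J)\xi$, with values $\alpha_0,\dots,\alpha_{J-1}$, and let $\beta=(1-Q_{J+1})\xi$. For $1\le i\le J-1$, the point $i/J$ cuts the interval $[\frac i{J+1},\frac{i+1}{J+1}]$ into pieces of lengths $\frac i{J(J+1)}$ and $\frac{J-i}{J(J+1)}$. Hence
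\[
\sum_{i=1}^{J-1}\min\{i,J-i\}\,|\alpha_i-\alpha_{i-1}|^2\le2J(J+1)\|\alpha-\beta\|^2.
\]
By Cauchy--Schwarz,
\[
|\alpha_i-\alpha_{\lfloor J/2\rfloor}|^2\le CJ^2\|\alpha-\beta\|^2\Big(1+\ln\frac J{\min\{i+1,J-i\}}\Big).
\]
The average over $i$ of the last factor is bounded. Therefore $\|Q\xi\|^2\le CJ^2(\|\xi-\alpha\|^2+\|\xi-\beta\|^2)$, which is \eqref{eq:poinc}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower} ii)}

We combine the two lemmas by localizing in $\cN$, as in \cite{LNSS}. The localization error involves the integral of the potential, so we first replace $V$ by
\[
v=\frac{Vf_0}{f_0+\eta}\le V,\qquad\eta=\eps^{3/2}.
\]
The scattering solution of $v$ is $(f_0+\eta)/(1+\eta)$. Thus $v$ has scattering length $\fa/(1+\eta)$, and $\int v\le8\pi/\eta$. We mark quantities belonging to $v$ by a prime. All previous estimates apply to them.

We first compare the two-body energies. Let $F(x,y)=f_0(|x-y|/\eps)$. For $\phi\in H^1(\Omega)$, integration by parts gives
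\begin{align*}
\int_\Omega\big(|\nabla(F\phi)|^2+V_\eps|F\phi|^2\big)&=\int_\Omega F^2|\nabla\phi|^2+\int_{\partial\Omega}F\,\partial_{\mathbf n}F\,|\phi|^2.
\end{align*}
The same identity holds with $F+\eta$ and $v_\eps$ in place of $F$ and $V_\eps$. The outer normal derivative $\partial_{\mathbf n}F$ is nonnegative, because $f_0$ is increasing and $\Lambda$ is convex. Hence the $V$-energy of $F\phi$ is at most the $v$-energy of $(F+\eta)\phi$. We choose $\phi=f'/(F+\eta)$. Since $f'\le2$, and $F\ge1/2$ for $r\ge2\eps$, we have $\|F\phi\|^2\ge(1-C\eta)\|f'\|^2$. Therefore
\begin{equation}\label{eq:ll}
\lambda\le(1+C\eta)\lambda',\qquad n^2(\lambda-\lambda')\le\cO_K(\eps^{1/2}).
\end{equation}
Furthermore $|g-g'|\le g\eta$. By \eqref{eq:diag}, passing from $g$ to $g'$ changes the form $\cS_K+\bH$ by at most $\cO_K(\eta)(\cN+1)$.

Let $\tau=\eps^{1/100}$ and $M=\tau^2n$. Choose $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$ and Lipschitz constants $C/M$, such that $\chi_1=0$ on $[M,\infty)$ and $\chi_2=0$ on $[0,M/2]$. The kinetic energy commutes with $\cN$. To treat the interaction $v_{12}=v_\eps(x_1-x_2)$, write $\psi=\sum_m\psi^m$ and $\psi^m=\sum_{s=0}^2\psi^{m,s}$. Here $m$ is the number of excitations among the particles $3,\dots,n$, and $s$ is the number among the particles $1,2$. Then
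\[
\sum_i\langle\psi_i,v_{12}\psi_i\rangle-\langle\psi,v_{12}\psi\rangle=-\frac12\sum_{i,m,s,s'}\big(\chi_i(m+s)-\chi_i(m+s')\big)^2\langle\psi^{m,s},v_{12}\psi^{m,s'}\rangle.
\]
The coefficients are $\cO(M^{-2})$ and vanish for $m<M/4$. For $s=0,1$ we have $\|v_{12}^{1/2}\psi^{m,s}\|^2\le C\|v_\eps\|_1\|\psi^m\|^2$, and $\|v_\eps\|_1\le C\eps^{-1/2}$. For $s=2$ we use $\psi^{m,2}=\psi^m-\psi^{m,0}-\psi^{m,1}$. Since $\sum_{m\ge M/4}\|\psi^m\|^2\le4\langle\cN\rangle/M$, summation over all pairs gives
\[
\sum_i\langle\psi_i,H'\psi_i\rangle\le(1+CM^{-2})\langle H'\rangle+Cn^2M^{-3}\eps^{-1/2}\langle\cN\rangle\le(1+CM^{-2})\langle H\rangle+\cO_K(\eps^{2/5})\langle\cN\rangle.
\]

We now apply Lemma \ref{lm:few} to $\psi_1$ and Lemma \ref{lm:many} to $\psi_2$, both for the potential $v$, and use \eqref{eq:ll} and \eqref{eq:tails}. For $\psi_1$ the errors are $CK^{-1/4}+\cO_K(\tau)(\cN+1)$. By \eqref{eq:ND} and the choice of $\theta$, the second term is at most $CK^{-2}(\bH+1)$. For $\psi_2$ all errors are absorbed by half of $c\,\cN$, because $\cN\ge M/2>\eps^{-1/2}$. Finally we divide by $1+CM^{-2}$ and note that $M^{-2}C_{n,\ell}\lesssim\eps^{1/2}$. This proves \eqref{eq:lower}. \qed

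\section{Analysis of the trial state}\label{sec:upper}

We assume \eqref{eq:regime} throughout this section, except in the proof of Proposition \ref{prop:upper} i). Set
\[
u=1-\tilde f^2,\qquad\cC=\sum_{p\ne0}\kappa_p\,\ph_p\otimes\ph_p=gG-2n\gamma.
\]
Since $|\gamma|\lesssim\eps$, Proposition \ref{prop:two} ii) implies
\begin{equation}\label{eq:u}
-\cO_K(\eps)\le u\le1,\qquad|u|\lesssim\frac\eps{r+\eps},\qquad|u-\cC/n|\lesssim\min\Big\{\frac\eps r,\frac{\eps^2}{r^2}\Big\}.
\end{equation}
In particular, uniformly in $y$,
\begin{equation}\label{eq:u2}
\|u(\cdot,y)\|_2\lesssim\eps,\qquad\|(u-\cC/n)(\cdot,y)\|_1\lesssim\eps^2,\qquad\|(u-\cC/n)(\cdot,y)\|_2\lesssim\eps^{3/2}.
\end{equation}
For $0<t\le1$ let $w_t=e^{-th_0}w$. The Neumann heat kernel on $\Lambda$ has integral one and is at most $Ct^{-3/2}$. From $h_0w\ge-\lambda f$ and \eqref{eq:w} we therefore get
\begin{equation}\label{eq:wt}
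w\ge w_t-C\eps t,\qquad|w_t|\le C\eps t^{-1/2},\qquad|w_t-4\pi\fa\eps e^{2t\Delta}G|\lesssim\eps^2/t.
\end{equation}
We also note that $\tilde f^2\le e^{-2(w-\gamma)}$.

\subsection{Typical configurations}

Given a configuration of $m\le n$ points $x_j$, we let $\rho_p=\sum_j\ph_p(x_j)$ and
\[
A(x)=\prod_j\tilde f(x,x_j)^2,\qquad Y(x)=\sum_ju(x,x_j).
\]
We call the configuration \emph{good} if
\begin{equation}\label{eq:good}
\Big\|\sum_jG(\cdot,x_j)\Big\|_2=\Big(\sum_{p\ne0}|p|^{-4}\rho_p^2\Big)^{1/2}\le n\eps^{3/10},
\end{equation}
and \emph{bad} otherwise. We also write $d_{ij}=(\nabla_x\ln f)(x_i,x_j)$.

\begin{lemma}\label{lm:bad}
For $k\in\{0,1,3\}$, the event $\mathcal B_k$ that $(x_{k+1},\dots,x_n)$ is bad has probability at most $\exp(-\eps^{-1/3})$. The same bound holds for $\E\big[1_{\mathcal B_3}|d_{12}\cdot d_{13}|\big]$.
\end{lemma}

\begin{proof}
We first bound $Z$ from below. Given $m<n$ points, let $U$ be the set of $x\in\Lambda$ at distance more than $\eps^{2/3}$ from all of them. Then $|\Lambda\setminus U|\lesssim\eps$, and on $U$ we have $\ln A\ge-\sum_j(u+u^2)(\cdot,x_j)$. By \eqref{eq:u}, \eqref{eq:u2} and $\int\cC(x,y)dx=0$, we have $\int_U(u+u^2)(x,x_j)dx\le\cO_K(\eps^2)$. Jensen's inequality on $U$ gives $\int A\ge\exp(-\cO_K(\eps))$. Integrating out the particles one at a time, we obtain
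\begin{equation}\label{eq:Z}
Z\ge\exp(-\cO_K(1)).
\end{equation}

Next we bound the product of the $\tilde f^2$ from above, by Onsager's smearing argument. Let $t=\eps^{2/3}$. By \eqref{eq:w} and Schur's test, $\|w-4\pi\fa\eps G\|_\op\le C\eps^2L$. Hence, for $m\le n$ points,
\[
\sum_{i,j}(w_t-\gamma)(x_i,x_j)\ge\sum_{p\ne0}\Big[e^{-2tp^2}\Big(\frac g{2np^2}-C\eps^2L\Big)-\frac{\kappa_p^2}{4n}1_\cL(p)\Big]\rho_p^2-C\eps^2Ln^2.
\]
For $p\in\cL$ the square bracket is at least $(\kappa_p-2tg)/(2n)-C\eps^2L$, which is positive since $\kappa_p\ge K^{-3}$. It is also positive for $K^2<p^2\le\eps^{-3/4}$. For the remaining $p$ we have $tp^2\ge\eps^{-1/12}$ and $\rho_p^2\le8n^2$, so their total contribution is at least $-1$. Using \eqref{eq:wt} to remove the diagonal and to replace $w_t$ by $w$, we find
\begin{equation}\label{eq:onsager}
\sum_{i<j}\ln\tilde f(x_i,x_j)^2\le\cO_K\big(1+n\eps t^{-1/2}+n^2\eps t\big)=\cO_K(\eps^{-1/3}).
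\end{equation}

Under Lebesgue measure, the left side of \eqref{eq:good} has mean at most $C\sqrt n$. It changes by at most $C$ when one point is moved. McDiarmid's inequality \cite{McD} states that such a function of at most $n$ independent variables exceeds its mean by $s$ with probability at most $e^{-cs^2/n}$. The bad configurations therefore have Lebesgue measure at most
\[
\exp(-cn\eps^{3/5})\le\exp(-cK^{-1/4}\eps^{-2/5}).
\]
Together with \eqref{eq:Z} and \eqref{eq:onsager}, this proves the first claim.

For the second claim we apply \eqref{eq:onsager} to $x_4,\dots,x_n$. We then use that $A\le\exp(\cO_K(1))$ for every configuration, and that $|d_{12}|\tilde f(x_1,x_2)^2\le C|\nabla_xw(x_1,x_2)|$, which is bounded in $L^2(\Omega)$.
\end{proof}

\begin{lemma}\label{lm:good}
For a good configuration, $0\le A\le e$ and
\[
\|A-1\|_2\lesssim\eps^{3/10},\qquad\langle\ph_p,A\rangle=\delta_{p0}-\kappa_p\rho_p/n+\cO_K(\eps^{3/5})\quad\text{for }p\in\cL\cup\{0\}.
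\]
\end{lemma}

\begin{proof}
Since $0\le\kappa_p\le g/p^2$, \eqref{eq:u2} and \eqref{eq:good} give
\begin{equation}\label{eq:Y}
\|Y\|_2\lesssim\eps^{3/10},\qquad\langle\ph_p,Y\rangle=\kappa_p\rho_p/n+\cO_K(\eps).
\end{equation}
Let $t=\eps^{1/5}$ and $\phi=2(w_t-\gamma-C\eps t)$. By \eqref{eq:wt}, $u\ge1-e^{-\phi}\ge\phi-\phi^2$, and $n\phi^2\lesssim\eps/t$. Using \eqref{eq:wt}, \eqref{eq:good} and $\|e^{2t\Delta}\|_{L^2\to L^\infty}\le Ct^{-3/4}$, we get
\[
\Big|\sum_j\phi(x,x_j)\Big|\lesssim t^{-3/4}\eps^{3/10}+t+\eps/t\lesssim\eps^{3/20}.
\]
Hence $Y\ge-1$ everywhere. For $|s|\le1$ we have $e^{-s}(1-s^2)\le1-s\le e^{-s}$, and therefore
\[
e^{-Y}\Big(1-\sum_ju(\cdot,x_j)^2\Big)\le A\le e^{-Y}\le e.
\]
By \eqref{eq:u2}, it follows that $\|A-e^{-Y}\|_1\lesssim\eps$, and so $\|A-e^{-Y}\|_2\lesssim\eps^{1/2}$. It remains to combine \eqref{eq:Y} with $|e^{-Y}-1|\le C|Y|$ and $|e^{-Y}-1+Y|\le CY^2$.
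\end{proof}

For $p,q\in\cL$, the function $\nabla\ph_p\cdot\nabla\ph_q$ is a linear combination of the $\ph_k$ with $|k|\le2K$. So if $(x_1,\dots,x_n)$ is good, then
\begin{equation}\label{eq:M}
M_{pq}:=\frac1n\sum_{i=1}^n(\nabla\ph_p\cdot\nabla\ph_q)(x_i)=p^2\delta_{pq}+\cO_K(\eps^{3/10}).
\end{equation}

\subsection{Gaussian fluctuations}

\begin{proof}[Proof of Proposition \ref{prop:upper} ii)]
Let $P$ be a monomial of degree $d$ and let $p\in\cL$. We denote by $X$ the vector formed by $X_p$ and the variables of $P$, and by $X'$ the same vector with the contribution of $x_1$ omitted. By symmetry,
\[
\E[X_pP(X)]=(1+\kappa_p)^{1/2}n^{1/2}\,\E[\ph_p(x_1)P(X)].
\]
Taylor's formula gives
\[
P(X)=P(X')+n^{-1/2}\sum_q(1+\kappa_q)^{1/2}\ph_q(x_1)\,\partial_qP(X')+C_d\,\cO_K(\eps)(1+|X|)^d.
\]
Given $x_2,\dots,x_n$, the variable $x_1$ has density $A/\int A$. If $(x_2,\dots,x_n)$ is good, Lemma \ref{lm:good} shows that the conditional expectations of $\ph_p(x_1)$ and of $\ph_p(x_1)\ph_q(x_1)$ are
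\[
-\kappa_p(1+\kappa_p)^{-1/2}n^{-1/2}X_p'+\cO_K(\eps^{3/5})\qquad\text{and}\qquad\delta_{pq}+\cO_K(\eps^{3/10}).
\]
Bad configurations contribute at most $C_d\eps$, by Lemma \ref{lm:bad} and $|X_q|\le n$. Changing $X'$ back to $X$, we obtain
\[
\E[X_pP]=-\kappa_p\E[X_pP]+(1+\kappa_p)\E[\partial_pP]+C_d\,\cO_K(\eps^{1/10})\,\E(1+|X|)^d,
\]
that is,
\begin{equation}\label{eq:stein}
\E[X_pP]=\E[\partial_pP]+C_d\,\cO_K(\eps^{1/10})\,\E(1+|X|)^d.
\end{equation}
Let $m_d$ be the maximum of $|\E P|$ over the monomials of degree at most $d$. Then $\E(1+|X|)^d\le C_dm_{d+1}$. For $\ell$ large, \eqref{eq:stein} therefore gives $m_{d+1}\le C_dm_d$, so that $m_d\le C_d$. Without its error term, \eqref{eq:stein} is the recursion that determines the Gaussian moments. The claim follows by induction on the degree.
\end{proof}

\subsection{The energy of the trial state}

\begin{proof}[Proof of Proposition \ref{prop:upper} iii)]
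The function $F=\prod_{i<j}f(x_i,x_j)$ satisfies the Neumann conditions, and
\[
HF=\Big(\frac{n(n-1)}2\lambda-\sum_{i,j,k\text{ distinct}}d_{ij}\cdot d_{ik}\Big)F.
\]
Integrating by parts, we get
\begin{equation}\label{eq:Ephi}
\langle\Phi,H\Phi\rangle=\frac{n(n-1)}2\lambda+\E\sum_i\Big|\sum_{j\ne i}\nabla_x\gamma(x_i,x_j)\Big|^2-n(n-1)(n-2)\,\E[d_{12}\cdot d_{13}].
\end{equation}
From now on $|X|^2=\sum_{p\in\cL}X_p^2$. By part ii), $\E|X|^2\lesssim1$ and
\begin{equation}\label{eq:var}
\E[\rho_p^2/n]=(1+\kappa_p)^{-1}+\cO_K(\eps^{1/10}).
\end{equation}
The sum over $i$ in \eqref{eq:Ephi} equals
\[
\frac1{16n}\sum_{p,q\in\cL}\kappa_p^2\kappa_q^2M_{pq}\rho_p\rho_q+\cO_K(\eps^{1/2})(1+|X|).
\]
By \eqref{eq:M}, \eqref{eq:var} and Lemma \ref{lm:bad}, its expectation is
\begin{equation}\label{eq:kin}
\sum_{p\in\cL}\frac{p^2\kappa_p^4}{16(1+\kappa_p)}+\cO_K(\eps^{1/10}).
\end{equation}

For the last term in \eqref{eq:Ephi} we condition on $(x_4,\dots,x_n)$. By Lemma \ref{lm:bad} we may assume that this configuration is good, and $A$, $\rho_p$ and $X$ now refer to it. Let $\tilde B$ be the operator with kernel $e^{2\gamma}f\nabla_xf$. The conditional density of $(x_1,x_2,x_3)$ is
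\[
Z_3^{-1}\prod_{i<j\le3}\tilde f(x_i,x_j)^2\prod_{i\le3}A(x_i),\qquad Z_3=1+\cO_K(\eps^{3/10}).
\]
Writing $\tilde f(x_2,x_3)^2=1-u(x_2,x_3)$, the conditional expectation of $d_{12}\cdot d_{13}$ becomes
\begin{equation}\label{eq:I}
Z_3^{-1}(I_1-I_2),\qquad I_1=\int_\Lambda A\,|W|^2,\qquad I_2=\tr\big(A\tilde BAuA\tilde B^*\big).
\end{equation}
Here $W(x)=\int\tilde B(x,y)A(y)dy$, and in the trace $A$ acts by multiplication. The kernel of $\tilde B+B$ is $\cO_K\big(|\nabla_xw|\,\eps/(r+\eps)\big)$. So Proposition \ref{prop:two} iv) gives
\begin{equation}\label{eq:Bt}
\|\tilde B+B\|_\op\lesssim\eps^2,\qquad\|\tilde B+B\|_{S^4}\le\|\tilde B+B\|_\op^{1/2}\|\tilde B+B\|_{S^2}^{1/2}\lesssim\eps^{5/4}.
\end{equation}

We start with $I_1$. By \eqref{eq:wp}, \eqref{eq:Bt} and Lemma \ref{lm:good}, we have $\|W\|_2\lesssim\eps^{13/10}$ and, for $p\in\cL$,
\[
\langle\nabla\ph_p,W\rangle=-p^2\langle w_p,A\rangle+\cO_K(\eps^2)=4\pi\fa\eps\,\kappa_p\rho_p/n+\cO_K(\eps^{8/5}).
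\]
Define
\[
W_0=4\pi\fa\eps\sum_{p\in\cL}\frac{\kappa_p\rho_p}{np^2}\nabla\ph_p,\qquad\text{so that}\qquad\|W_0\|_\infty\lesssim\eps^{3/2}|X|.
\]
We use $|W|^2\ge2W\cdot W_0-|W_0|^2$, and then replace the weight $A$ by $1$ with the help of $\|A-1\|_2\lesssim\eps^{3/10}$. This gives $I_1\ge\|W_0\|_2^2-\cO_K(\eps^{31/10})(1+|X|^2)$, that is,
\begin{equation}\label{eq:I1}
n^3I_1\ge\sum_{p\in\cL}\frac{g^2\kappa_p^2}{4p^2}\,\frac{\rho_p^2}n-\cO_K(\eps^{1/10})(1+|X|^2).
\end{equation}

For $I_2$ we use H\"older's inequality with the Schatten exponents $4,2,4$. By Proposition \ref{prop:two} iv), \eqref{eq:u2} and Lemma \ref{lm:good},
\[
\|B\|_{S^4}\le C\eps,\qquad\|(A-1)B\|_{S^4}\lesssim\eps^{23/20},\qquad\|u\|_{S^2}\lesssim\eps,\qquad\|AuA-\cC/n\|_{S^2}\lesssim\eps^{13/10}.
\]
Together with \eqref{eq:Bt}, this gives
\[
I_2=\frac1n\sum_{p\ne0}\kappa_p\|B\ph_p\|^2+\cO_K(\eps^{63/20}).
\]
For $p\in\cL$, \eqref{eq:wp} shows that $n^2\|B\ph_p\|^2=g^2/(4p^2)+\cO_K(\eps)$. For the other modes,
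\[
\sum_{|p|>K}\kappa_p\|B\ph_p\|^2\le\Big(\sum_{|p|>K}\kappa_p^2\Big)^{1/2}\|B\|_{S^4}^2\le CgK^{-1/2}\eps^2.
\]
Hence
\begin{equation}\label{eq:I2}
n^3I_2\le\sum_{p\in\cL}\frac{g^2\kappa_p}{4p^2}+CK^{-1/4}.
\end{equation}

Omitting three particles changes $\rho_p$ by a bounded amount, so \eqref{eq:var} applies in \eqref{eq:I1}. Inserting \eqref{eq:kin}, \eqref{eq:I}, \eqref{eq:I1} and \eqref{eq:I2} into \eqref{eq:Ephi}, we arrive at
\[
\langle\Phi,H\Phi\rangle\le\frac{n(n-1)}2\lambda+\sum_{p\in\cL}\Big[\frac{p^2\kappa_p^4}{16(1+\kappa_p)}+\frac{g^2\kappa_p}{4p^2(1+\kappa_p)}\Big]+CK^{-1/4}.
\]
Since $g=p^2\kappa_p(1+\kappa_p/2)$, the square bracket equals
\[
\frac{p^2\kappa_p^3(4+\kappa_p)}{16}=\frac12\Big[E_p-p^2-g+\frac{g^2}{2p^2}\Big].
\]
The sum is thus $\cS_K\le\cS$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper} i)]
We use the trial state \eqref{eq:trial} with $\gamma=0$. The identities \eqref{eq:Ephi} and \eqref{eq:I} hold for every configuration. By Proposition \ref{prop:two} ii),
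\[
1-\min\{1,C\eps/r\}\le f^2\le1+C\eps.
\]
For small $\nu$ this gives $A\le2$ and $Z_3\ge1-C\nu\ge1/2$. Moreover $I_1\ge0$, and $|I_2|\le C\|\tilde B\|_{S^4}^2\|u\|_{S^2}\le C\eps^3$. The last term in \eqref{eq:Ephi} is therefore at most $C\nu^3$.
\end{proof}

\section{Proof of Theorem \ref{thm} and Corollary \ref{cor}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm}]
Let $K=\eps^{-\theta}$ and $\delta=\theta/200$. Then $\nu\le K^{1/100}$, with room to spare for the rescaling of $\ell$ made in Section \ref{sec:setting}. We first assume that $V$ is bounded.

\emph{Energy and depletion.} By \eqref{eq:lambda}, it suffices to prove \eqref{eq:energy} in the form $|e_{n,\ell}-C_{n,\ell}|\le CR_{n,\ell}$.

If $\nu<K^{-1/4}$, parts i) of Propositions \ref{prop:lower} and \ref{prop:upper}, together with \eqref{eq:tails}, give
\[
|e_{n,\ell}-C_{n,\ell}|\le C\nu,\qquad n_+\le C(\zeta+\nu),\qquad\cD\le C\nu^2.
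\]
Since $R_{n,\ell}=\nu$ in this case, \eqref{eq:energy} and \eqref{eq:depl} follow.

Otherwise \eqref{eq:regime} holds and $K^{-1/4}\le R_{n,\ell}$. Propositions \ref{prop:lower} ii) and \ref{prop:upper} iii) give
\begin{equation}\label{eq:e0}
|e_{n,\ell}-C_{n,\ell}|\le CK^{-1/4},\qquad\langle\Phi,H\Phi\rangle\le e_{n,\ell}+CK^{-1/4}.
\end{equation}
For $\psi$ as in part ii) of the theorem, \eqref{eq:lower} then shows that
\[
\langle\psi_1,\bH\psi_1\rangle+\langle\psi_2,\cN\psi_2\rangle\le C(\zeta+K^{-1/4}).
\]
We have $n_+=\sum_i\langle\psi_i,\cN\psi_i\rangle$ and $\cD\|\psi_2\|^2\le\langle\psi_2,\cN\psi_2\rangle$. Applying \eqref{eq:ND} to $\psi_1$ and using \eqref{eq:tails}, we obtain \eqref{eq:depl}. The bound \eqref{eq:BEC} follows from $\cD\le Cg^{3/2}$.

\emph{Spectrum, lower bound.} Under the assumptions of iii), \eqref{eq:regime} holds. We have $\fe_j\le j\fe_1\le CjK^{1/200}$. Since $E_p/|p|$ is increasing in $|p|$, the levels $\fe_0,\dots,\fe_j$ involve at most $j$ excitations, all with $|p|\le j\pi$. For large $\ell$ they are therefore also the lowest eigenvalues of $\bH$. The map $\psi\mapsto(\psi_1,\psi_2)$ is an isometry, and $\cN\ge\eps^{-1/2}$ on $\psi_2$. So \eqref{eq:lower}, \eqref{eq:e0} and the min-max principle give
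\begin{equation}\label{eq:ejlow}
e^{(j)}_{n,\ell}-e_{n,\ell}\ge\fe_j-C_jK^{-1/4}.
\end{equation}

\emph{Spectrum, upper bound.} Let $\Psi$ be the normalized positive ground state. By \eqref{eq:ejlow} with $j=1$, the spectral gap is at least $\pi^2/2$. Hence \eqref{eq:e0} implies
\begin{equation}\label{eq:TV}
\|\Psi^2-\Phi^2\|_1\le CK^{-1/8}.
\end{equation}
The Ornstein--Uhlenbeck operator $\sum_{p\in\cL}E_p(-\partial_p^2+X_p\partial_p)$ has lowest eigenvalues $\fe_0,\dots,\fe_j$. Let $\mathcal P$ be the span of $j+1$ corresponding products of Hermite polynomials. They have degree at most $j$ and depend only on $X=(X_p)_{0<|p|\le j\pi}$.

Let $P\in\mathcal P$ have norm one in the standard Gaussian measure. Set $\tilde P=P(X)\chi(K^{-1/(100j)}|X|)$, where $\chi$ is a fixed smooth cutoff equal to one near zero. The eigenvalue equation for $\Psi$ gives
\[
\langle\tilde P\Psi,(H-e_{n,\ell})\tilde P\Psi\rangle=\int\Psi^2\sum_{p,q}(1+\kappa_p)^{1/2}(1+\kappa_q)^{1/2}M_{pq}\,\partial_p\tilde P\,\partial_q\tilde P.
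\]
The sum on the right is bounded by $C_jK^{1/40}$, and $\tilde P^2\le C_jK^{1/50}$. By \eqref{eq:TV}, we can replace $\Psi^2$ by $\Phi^2$, both here and in $\|\tilde P\Psi\|^2$.

Under $\Phi^2dx$ all moments of $X$ are bounded, by Proposition \ref{prop:upper} ii). Markov's inequality with a high enough moment allows us to remove the cutoff at a cost $C_jK^{-1}$. We then use \eqref{eq:M}, Lemma \ref{lm:bad}, Proposition \ref{prop:upper} ii) and $p^2(1+\kappa_p)=E_p$. The result is
\[
\langle\tilde P\Psi,(H-e_{n,\ell})\tilde P\Psi\rangle\le\fe_j+C_jK^{-1/10},\qquad\big|\|\tilde P\Psi\|^2-1\big|\le C_jK^{-1/8+1/50}.
\]
The min-max principle gives $e^{(j)}_{n,\ell}-e_{n,\ell}\le\fe_j+C_jK^{-1/10}$. This proves \eqref{eq:spec}.

\emph{General potentials.} Let $V_k=\min\{V,k\}$. As $k\to\infty$, the quadratic forms in \eqref{eq:H} and \eqref{eq:a} increase to those of $V$. By Fatou's lemma and Rellich's theorem, the scattering lengths converge, and so does each eigenvalue at fixed $n$ and $\ell$. The constants $\fb$ of the $V_k$ are bounded, so they converge along a subsequence. All our estimates are uniform in $k$, and hence \eqref{eq:energy} and \eqref{eq:spec} pass to the limit. So does \eqref{eq:depl}, because a state $\psi$ as in ii) satisfies the same hypothesis for $V_k$ with a number $\zeta_k\to\zeta$.
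\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Here $g\ge8\pi\fa$. For a radial function, the sum over $\pi\{0,1,\dots\}^3\setminus\{0\}$ equals $\frac18(\Sigma_3+3\Sigma_2+3\Sigma_1)$, where $\Sigma_d$ is the sum over $\pi\mathbb Z^d\setminus\{0\}$.

The function $h(p)=E_p-p^2-g+g^2/(2p^2)$ satisfies
\[
0\le h\le\min\{g^2/p^2,\,g^3/|p|^4\},\qquad|D^2h|\le Cg^2|p|^{-4},
\]
and $h=g^2/(2p^2)+\cO(g)$ for $p^2\le g$. The midpoint rule therefore gives
\[
\Sigma_3=\frac1{\pi^3}\int_{\R^3}h+\cO(g^2)=\frac{32\sqrt2}{15\pi^2}g^{5/2}+\cO(g^2),\qquad\Sigma_2=\frac{g^2\ln g}{2\pi}+\cO(g^2),\qquad\Sigma_1=\cO(g^2).
\]
With $g=8\pi\fa\nu$, this becomes
\[
\cS(g)=\frac{512\sqrt\pi}{15}(\fa\nu)^{5/2}+6\pi\fa^2\nu^2\ln g+\cO(\nu^2).
\]
Inserting this into \eqref{eq:energy}, and using $\nu=\rho\ell^2$ and $\ell^2/g=(8\pi\fa\rho)^{-1}$, we obtain \eqref{eq:surface}.

The function $s(p)=\sinh^2\vartheta_p$ satisfies $s+|p||\nabla s|\le C\min\{g^{1/2}/|p|,\,g^2/|p|^4\}$. In the same way we find
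\[
\cD(g)=\frac1{8\pi^3}\int_{\R^3}s+\cO(g)=\frac8{3\sqrt\pi}(\fa\nu)^{3/2}+\cO(\nu).
\]
The second claim now follows from \eqref{eq:depl} with $\zeta=0$.
\end{proof}

\appendix

\section{The two-body problem in the Neumann box}\label{app}

This appendix contains the proof of Proposition \ref{prop:two}. Points of $\Omega$ are denoted by $z=(x,y)$ and $z'=(x',y')$, and we write $r'=|x'-y'|$. The method of images gives
\begin{equation}\label{eq:green}
-C\le\cG(z,z')\le\frac C{|z-z'|^4},\qquad|\nabla\cG(z,z')|\le\frac C{|z-z'|^5},\qquad|G(x,y)|\le\frac Cr.
\end{equation}
If $x$ lies on a face of $\Lambda$, at distance $d(x)$ from the edges of that face, and if $r\le d(x)/2$, it also gives
\begin{equation}\label{eq:image}
4\pi G(x,y)=\frac2r+\cO\big(d(x)^{-1}\big).
\end{equation}
Since $h_0G(x,y)=2\delta(x-y)-2$, we have
\begin{equation}\label{eq:GG}
2\int_\Lambda\cG\big(z,(x',x')\big)dx'=G(x,y).
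\end{equation}
Let $\omega(x,y)=1-f_0(r/\eps)$ and $\sigma_0=V_\eps(1-\omega)$. By \eqref{eq:f0},
\[
-\Delta_z\omega=\sigma_0,\qquad0\le\omega\le\frac{C\eps}{r+\eps},\qquad|\nabla\omega|\le\frac{C\eps}{r^2}.
\]

\medskip\noindent\emph{Bounds of leading order.} The trial function $1-\omega$ shows that $\lambda\le C\eps$. From $f=1-\cG\sigma+\lambda\cG f$ and $\cG\ge-C$ we get $\|f\|_\infty\le1+C\lambda+C\lambda\|f\|_\infty$. Hence $-C\eps\le w\le1$. Moreover
\begin{equation}\label{eq:weq}
w=\cG\sigma+\lambda\cG w,
\end{equation}
and so $\int|\cG(z,z')|\sigma(z')dz'\le\cG\sigma+C\lambda\le C$.

Extend $f$ and $\sigma$ to $\R^6$ by even reflections. Testing $-\Delta f+\sigma=\lambda f$ against a bump function at scale $\eps$ shows that $\sigma$ has mass at most $C\eps^4$ in any ball of radius $\eps$. In $\Omega$ it is supported in $\{r\le\eps\}$. Thus
\begin{equation}\label{eq:mass}
\int_{\Omega\cap\{|z-z'|\le s\}}\sigma(z')dz'\le C\eps s^3\qquad\text{for }s\ge\eps.
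\end{equation}
This proves v). Indeed, the region $|z-z'|\le\eps$ contributes at most $C\eps^2\lambda$, and by \eqref{eq:green} and \eqref{eq:mass} its complement contributes at most $C\eps\lambda$.

Let $|u|\le1$ and $k=\cG(\sigma u)$. Then $|k|\le C$. If $r\ge2\eps$, the point $z$ has distance at least $r/3$ from the support of $\sigma$. Hence \eqref{eq:green} and \eqref{eq:mass} give the first two of the bounds
\begin{equation}\label{eq:adm}
|k|\le\frac{C\eps}{r+\eps},\qquad|\nabla k|\le\frac{C\eps}{r^2}\ \ \text{for }r\ge2\eps,\qquad\int_{\Omega\cap\{|z-z'|\le\eps\}}|\nabla k(z')|^2dz'\le C\eps^4.
\end{equation}
The third follows by testing $h_0k=\sigma u-\int\sigma u$ against $\chi^2k$, where $\chi$ is a cutoff at scale $\eps$. By \eqref{eq:weq}, $w$ satisfies \eqref{eq:adm} as well. Inserting $|w|\le C\eps/(r+\eps)$ into \eqref{eq:green}, we find $|\cG w|\le C\eps$ and $|\nabla\cG w|\le C\eps L$. This proves \eqref{eq:wG}.

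To prove iv), split each kernel into its parts in $\{r\ge2\eps\}$ and in $\{r<2\eps\}$. By \eqref{eq:adm} and a decomposition into cubes of side $\eps$, the second part has operator norm at most $C\eps^2$ and Hilbert--Schmidt norm at most $C\eps^{1/2}$. Its $S^4$ norm is therefore at most $C\eps^{5/4}$. For the first part, which we call $B''$, the operator bounds follow from Schur's test and the Hilbert--Schmidt bound by integration. The kernel of $B''B''^*$ is bounded by $C\eps^2/r$, so that
\[
\|\chi B''\|_{S^4}^4\le C\eps^4\int_\Omega\frac{|\chi(x)|^2|\chi(y)|^2}{r^2}\,dxdy\le C\eps^4\|\chi\|_2^2.
\]

\medskip\noindent\emph{Comparison with the scattering solution.} We have $\sigma-\sigma_0=\sigma\omega-\sigma_0w$. Insert $\sigma=h_0w+\lambda f$ and $\sigma_0=-\Delta_z\omega$ on the right side, and integrate by parts. For $\phi\in H^1(\Omega)$ this gives
\begin{equation}\label{eq:id}
\int_\Omega(\sigma-\sigma_0)\phi=\lambda\int_\Omega f\omega\phi+\int_\Omega(\omega\nabla w-w\nabla\omega)\cdot\nabla\phi+\int_{\partial\Omega}w\phi\,\partial_{\mathbf n}\omega.
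\end{equation}
We record three consequences of \eqref{eq:adm}.
\begin{itemize}
\item[(a)] The function $x\mapsto\int(\omega|\nabla w|+|w||\nabla\omega|)dy$ has root mean square at most $C\eps^2L$ on every cube of side $\eps$ in $\Lambda$.
\item[(b)] For $x\in\partial\Lambda$ we have $\int|w||\nabla\omega|dy\le C\eps^2L$. The same holds with $x$ and $y$ exchanged.
\item[(c)] On the face $y^{(1)}=0$ we have $|\partial_{\mathbf n}\omega|\le\eps x^{(1)}/r^3$. So the integral of $|w\,\partial_{\mathbf n}\omega|$ over $y$ in this face is at most $C\eps^2/(x^{(1)}+\eps)$. The other faces are analogous.
\end{itemize}

Take $\phi=u(x,y)\xi(x)$. The integral of $|\xi|$ over any section of $\Lambda$ parallel to a face is at most $C\|\xi\|_{H^1}$. By (a)--(c), the right side of \eqref{eq:id} is therefore bounded by $C\eps^2L\|u\|_{C^1}\|\xi\|_{H^1}$. In $\int\sigma_0\phi$ we replace $u(x,y)$ by $u(x,x)$, and extend the integration over $y$ to $\R^3$. The second step affects only points $x$ within distance $\eps$ of $\partial\Lambda$. Both steps cost at most $C\eps^2\|u\|_{C^1}\|\xi\|_{H^1}$, and \eqref{eq:T} follows.

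In particular $\lambda=8\pi\fa\eps+\cO(\eps^2L)$. The functions $w_p$ solve
\[
(p^2-\Delta)w_p=\int\sigma(\cdot,y)\ph_p(y)dy-\lambda\delta_{p0}+\lambda w_p,
\]
and $w_0$ has mean zero. Applying \eqref{eq:T} with $u(x,y)=\ph_p(y)$ gives \eqref{eq:wp}.

Next we prove the second bound in \eqref{eq:w}. It is trivial for $r<2\eps$. For fixed $z$ with $r\ge2\eps$, let $\phi(z')$ be $\cG(z,z')$ multiplied by a cutoff that equals one for $|z-z'|\ge r/4$ and vanishes for $|z-z'|\le r/8$. Then $\int\sigma\phi=(\cG\sigma)(z)$, and
\[
|\phi|\le C(r+|z-z'|)^{-4},\qquad|\nabla\phi|\le C(r+|z-z'|)^{-5}.
\]
We bound $|z-z'|$ from below by $|x-x'|$ or by $|y-y'|$. The integrals $\int_{\R^3}(r+|x'|)^{-5}dx'$ and $\int_{\R^2}(r+|x'|)^{-4}dx'$ are both $\cO(r^{-2})$, and $\int_{\R^3}(r+|x'|)^{-4}dx'=\cO(r^{-1})$. So (a) and (b) bound the right side of \eqref{eq:id} by $C\eps^2L/r^2$. Treating $\int\sigma_0\phi$ as before and using \eqref{eq:GG}, we get
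\[
\int\sigma_0\phi=4\pi\fa\eps G(x,y)+\cO(\eps^2/r^2).
\]
Together with \eqref{eq:wG}, this completes the proof of ii).

\medskip\noindent\emph{The ground state energy.} Let $\Sigma$ be the face $x^{(1)}=0$ of $\Lambda$. The twelve faces of $\Omega$ contribute equally to \eqref{eq:id} with $\phi=1$. Hence
\begin{equation}\label{eq:lam}
\lambda=\int_\Omega\sigma_0+\lambda\int_\Omega f\omega-12I,\qquad I=\int_\Sigma dx\int_\Lambda dy\,w(x,y)\,\eps^{-1}f_0'(r/\eps)\frac{y^{(1)}}r.
\end{equation}
The first two terms are
\[
\int_\Omega\sigma_0=8\pi\fa\eps-3\eps^2\int_{\R^3}Vf_0|x^{(1)}|\,dx+\cO(\eps^3),\qquad\lambda\int_\Omega f\omega=8\pi\fa^2\eps^2\int_\Omega\frac1r+\cO(\eps^3L).
\]

To compute $I$, we first show that $w$ has a limit near a point of $\Sigma$. Fix $x_0\in\Sigma$ with $d(x_0)\ge s\eps$, where $s\ge2$, and consider
\[
W(x,y)=w(x_0+\eps x,\,x_0+\eps y),
\]
extended evenly in $x^{(1)}$ and in $y^{(1)}$. Let $\tilde W$ be a second such function, for other values of $\eps$ and $x_0$ but the same $s$. In the ball of radius $s$ in $\R^6$,
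\[
(-\Delta+\tilde V)(W-\tilde W)=\cO(s^{-3}),
\]
where $\tilde V\ge0$ is the reflected potential. Kato's inequality gives $-\Delta|W-\tilde W|\le Cs^{-3}$. By \eqref{eq:w}, the average of $|W-\tilde W|$ over the ball is $\cO(1/s)$. The mean value inequality then yields $|W-\tilde W|\le C/s$ in the ball of radius $s/2$. Consequently there is a function $W_\infty$ on the half-space $y^{(1)}\ge0$, depending only on $V$, such that
\begin{equation}\label{eq:Winf}
|w(x_0,x_0+\eps y)-W_\infty(y)|\le C/s\qquad\text{for }|y|\le s/2.
\end{equation}

Now take $x_0$ at the center of $\Sigma$ and $\eps=c|y|^{-2}$. Then \eqref{eq:w}, \eqref{eq:image} and \eqref{eq:Winf} show that
\[
W_\infty(y)=\frac{2\fa}{|y|}+\cO\Big(\frac{\ln|y|}{|y|^2}\Big)\qquad\text{for }|y|\ge2.
\]
The integral of $y^{(1)}$ over the unit half-sphere is $\pi$. So there is a constant $\beta_0$, with $|\beta_0|\le C$, such that for $T\ge2$
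\[
\int_{|y|<T,\ y^{(1)}>0}W_\infty(y)f_0'(|y|)\frac{y^{(1)}}{|y|}\,dy=2\pi\fa^2\ln T+\beta_0+\cO\Big(\frac{\ln T}T\Big).
\]

We split $I$ at $r=\eps^{1/2}$. In the part with $r<\eps^{1/2}$, the points $x$ with $d(x)<2\eps^{1/2}$ contribute $\cO(\eps^{5/2}L)$, by (b). For the other points we use \eqref{eq:Winf} with $s=d(x)/\eps$. This produces an error $\cO(\eps^{5/2}/d(x))$, whose integral is again $\cO(\eps^{5/2}L)$. The part with $r<\eps^{1/2}$ thus equals
\[
\eps^2\big(\pi\fa^2L+\beta_0\big)+\cO(\eps^{5/2}L).
\]
By \eqref{eq:w}, the part with $r>\eps^{1/2}$ equals $\fa^2\eps^2J(\eps^{1/2})+\cO(\eps^{5/2}L)$, where
\[
J(t)=\int_\Sigma dx\int_{\Lambda\cap\{r>t\}}dy\,4\pi G(x,y)\frac{y^{(1)}}{r^3}.
\]
From \eqref{eq:green} and \eqref{eq:image},
\[
-tJ'(t)=2\pi+\cO\Big(\int_\Sigma\min\{1,t/d(x)\}\,dx\Big)=2\pi+\cO(t|\ln t|).
\]
Hence $J(t)=-2\pi\ln t+\beta_1+\cO(t|\ln t|)$ for a numerical constant $\beta_1$. Altogether,
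\[
I=\eps^2\big(2\pi\fa^2L+\beta_0+\fa^2\beta_1\big)+\cO(\eps^{5/2}L).
\]
Inserting this into \eqref{eq:lam} gives \eqref{eq:lambda}, with
\begin{equation}\label{eq:b}
\fb=-\frac32\int_{\R^3}Vf_0|x^{(1)}|\,dx-6\beta_0+\fa^2\Big(4\pi\int_\Omega\frac{dxdy}{|x-y|}-6\beta_1\Big).
\end{equation}
This completes the proof of Proposition \ref{prop:two}. \qed

\end{document}
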